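\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\FF{\mathbb F}
\def\TT{\mathbb T}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\hatZZ{\widehat{\mathbb Z}}
\def\va{{\boldsymbol a}}
\def\vb{{\boldsymbol b}}
\def\vc{{\boldsymbol c}}
\def\ve{{\boldsymbol e}}
\def\vj{{\boldsymbol j}}
\def\vk{{\boldsymbol k}}
\def\vu{{\boldsymbol u}}
\def\vv{{\boldsymbol v}}
\def\vw{{\boldsymbol w}}
\def\vx{{\boldsymbol x}}
\def\vy{{\boldsymbol y}}
\def\vz{{\boldsymbol z}}
\def\valf{{\boldsymbol\alpha}}
\def\vbet{{\boldsymbol\beta}}
\def\vth{{\boldsymbol\theta}}
\def\vnull{{\boldsymbol 0}}
\def\fd{\mathfrak d}
\def\fS{\mathfrak S}
\def\fJ{\mathfrak J}
\def\scrC{\mathcal C}
\def\scrD{\mathcal D}
\def\scrE{\mathcal E}
\def\scrG{\mathcal G}
\def\scrT{\mathcal T}
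\def\scrW{\mathcal W}
\def\scrX{\mathcal X}
\def\one{\mathbf 1}
\def\SL{\operatorname{SL}}
\def\tr{\operatorname{tr}}
\def\Kl{\operatorname{Kl}}
\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}
\def\GamGG{\Gamma_0\backslash G_0}

\title{The number of integer vectors with a given Frobenius number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marklof showed that the Frobenius number of a random integer vector in an expanding $d$-dimensional domain has, after rescaling, a limit distribution. For $d\geq5$ we refine this to an asymptotic formula for the number of vectors whose Frobenius number equals a prescribed integer $N$. There is no averaging over $N$ and no exceptional set. The main term combines the law of the covering radius of a simplex with Euler products. The proof rests on (a) writing the Frobenius number as the determinant of a matrix with one linear constraint on each column, and (b) counting such matrices by Kloosterman sums. Weil's bound suffices for $d\geq 6$. For $d=5$ it just fails, and we find additional cancellation.
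\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Let $\hatZZ^d$ be the set of primitive vectors in $\ZZ^d$. If $\va\in\hatZZ^d$ has all coefficients $a_j\geq2$, its \emph{Frobenius number} $F(\va)$ is the largest integer outside the semigroup $a_1\ZZ_{\geq0}+\dots+a_d\ZZ_{\geq0}$. Throughout we write
\[
n=d-1,\qquad \Pi(\va)=(a_1\cdots a_d)^{1/n}.
\]
Marklof \cite{Marklof} proved that, for $d\geq3$ and bounded $\scrD\subset\RR_{\geq0}^d$ with boundary of measure zero,
\begin{equation}\label{marklof}
\lim_{T\to\infty}\frac1{T^d}\#\bigg\{\va\in\hatZZ^d\cap T\scrD:\ a_j\geq 2,\ \frac{F(\va)}{\Pi(\va)}>R\bigg\}=\frac{\vol(\scrD)}{\zeta(d)}\,\Psi_d(R),
\end{equation}
with a continuous function $\Psi_d$. This describes $F(\va)$ on the scale of its typical size $T^{d/n}$. Since about $T^d$ vectors share about $T^{d/n}$ values, one may expect each integer in the relevant range to occur about $T^{d-d/n}$ times. Our main result determines the frequency of every such integer.

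\begin{thm}\label{thmMain}
Let $d\geq5$. There are locally integrable functions $\psi_d(\,\cdot\,,N)\geq0$, $N=1,2,\ldots$, with the following property. Let $\scrD$ be a bounded set with closure in $\RR_{>0}^d$ and boundary of Lebesgue measure zero, and let $C>0$. Then, as $T\to\infty$,
\begin{equation}\label{main}
\#\big\{\va\in\hatZZ^d\cap T\scrD: F(\va)=N\big\}
=\frac1{\zeta(d)}\int_{T\scrD}\psi_d\bigg(\frac N{\Pi(\valf)},N\bigg)\frac{d\valf}{\Pi(\valf)}+o\big(T^{d-d/n}\big),
\end{equation}
uniformly for all integers $1\leq N\leq CT^{d/n}$.
\end{thm}

The law \eqref{marklof} was preceded by results for $d=3$ in \cite{BS}, \cite{SSU}, \cite{Ustinov}. It has since been given a power rate of convergence \cite{Li} (see also \cite{Schmidt}), tail asymptotics \cite{Strom}, and versions in which one coefficient is fixed \cite{EMSS}, \cite{ELS} or $\va$ lies on a subvariety \cite{BKL}. All of these concern the rescaled Frobenius number. Every positive integer is known to be the Frobenius number of a semigroup with three generators \cite{RGG}, but we are not aware of an earlier asymptotic formula for the number of occurrences of an individual value in an expanding domain.

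We now describe $\psi_d$. Let $G_0=\SL(n,\RR)$, $\Gamma_0=\SL(n,\ZZ)$, and let $\mu_0$ be the Haar measure giving $\GamGG$ volume one. For $A\in G_0$ let $\rho(A)$ be the covering radius of the simplex $\Delta=\{\vx\in\RR_{\geq0}^n:\sum x_j\leq1\}$ with respect to the lattice $\ZZ^nA$. The function $\rho$ is continuous and proper on $\GamGG$, and $\Psi_d(R)=\mu_0(\rho>R)$ \cite{Marklof}, \cite{Li}. Put $\rho_*=\min\rho>0$.

We will see that for almost every $A$ there is exactly one integer $n\times n$ matrix $\kappa$ with $\rho(A)=\tr(\kappa A)$. The class $[\kappa]=\kappa\Gamma_0$ depends only on the lattice, and we call it the \emph{type} of the lattice. Let $\psi_\kappa(R)\,dR$ be the distribution of $\rho$ under the restriction of $\mu_0$ to the lattices of type $[\kappa]$. Thus $\sum_{[\kappa]}\psi_\kappa=-\Psi_d'$.

Let $\vk_1,\ldots,\vk_n$ be the rows of $\kappa$, and put $\vk_d=\vnull$. For an $n\times d$ matrix $B$ with columns $\vb_1,\ldots,\vb_d$ define
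\begin{equation}\label{Fkappa}
F_\kappa(B)=\det\begin{pmatrix}\vb_1&\cdots&\vb_d\\ \vk_1\vb_1-1&\cdots&\vk_d\vb_d-1\end{pmatrix}.
\end{equation}
For a prime $p$, let $\sigma_{\kappa,p}$ be the probability density of $F_\kappa(B)\in\ZZ_p$, where $B$ is uniformly distributed among the $p$-adic integer matrices of rank $n$ modulo $p$. It depends only on $[\kappa]$.

\begin{thm}\label{thmDensity}
Let $d\geq5$. Each $\sigma_{\kappa,p}$ is continuous and positive on $\ZZ_p$, and $\sigma_{\kappa,p}=1+O(p^{-2})$. Theorem \ref{thmMain} holds with
\begin{equation}\label{density}
\psi_d(R,N)=\sum_{[\kappa]}\fS_\kappa(N)\,\psi_\kappa(R),\qquad \fS_\kappa(N)=\prod_p\sigma_{\kappa,p}(N).
\end{equation}
Only finitely many types contribute when $R$ is bounded.
\end{thm}

In particular each $\fS_\kappa$ is bounded above and below by positive constants and has mean value one. Summing \eqref{main} over $N$ therefore gives back \eqref{marklof} for $d\geq5$. Another consequence is that no large integer is missed.

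\begin{cor}
Let $d\geq5$ and $0<\lambda_1<\lambda_2$ with $\lambda_1<\rho_*^{-n/d}$. Then every sufficiently large integer $N$ is the Frobenius number of $\asymp N^{d-2}$ primitive vectors $\va$ with
\[
\lambda_1N^{1-1/d}\leq a_j\leq\lambda_2N^{1-1/d}\qquad(j=1,\ldots,d).
\]
\end{cor}

The threshold is sharp: for $\lambda_1>\rho_*^{-n/d}$ and large $N$ there is no such vector, by the bound $F(\va)+\sum a_j\geq\rho_*\Pi(\va)$ of \cite{AG}.

We expect Theorem \ref{thmMain} to hold also for $d=3$ and $d=4$, but we do not prove this. For $d=4$ our estimates fall short by a power of $T$. For $d=3$ one has to solve, up to terms of lower order, the equation $x_1x_2x_3+y_1y_2y_3=N$ in six variables of equal size. Furthermore, we do not treat individual values beyond $CT^{d/n}$, or domains that touch the coordinate hyperplanes.

The paper is organized as follows. Section \ref{secDet} reduces the problem to counting solutions of $F_\kappa(B)=N$. Section \ref{secDiv} bounds common divisors of minors, and Section \ref{secLoc} treats the local densities. In Section \ref{secKl} we fix an $n\times n$ minor of the matrix in \eqref{Fkappa}. The equation then becomes a bilinear congruence modulo this minor, and Weil's bound settles $d\geq6$. Section \ref{secFive} deals with $d=5$, and Section \ref{secLimit} completes the proofs. Kloosterman sums were used earlier in this circle of problems in \cite{Ustinov} and \cite{ELS}.

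We write $e(x)=\mathrm e^{2\pi ix}$, $\TT=\RR/\ZZ$, and $\|x\|$ for the distance to $\ZZ$. The number $\epsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $d$, $\epsilon$, $\kappa$ and the fixed weights and domains, but never on $N$. The divisor bound is used without comment.

\section{Determinantal interpretation}\label{secDet}

For a real $n\times d$ matrix $B$ define $\va(B)\in\RR^d$ by
\[
\det\begin{pmatrix}B\\ \vw\end{pmatrix}=\vw\cdot\va(B)\qquad(\vw\in\RR^d).
\]
An integer matrix $B$ is \emph{primitive} if $\va(B)$ is primitive, that is, if $B$ has rank $n$ modulo every prime. Its rows are then a basis of $\ZZ^d\cap\va(B)^\perp$. Every $\va\in\hatZZ^d$ arises from exactly one left $\Gamma_0$-orbit of primitive matrices.

If $\va=\va(B)\in\RR_{>0}^d$, put
\[
A(B)=\Pi(\va)^{-1}(a_1\vb_1,\ldots,a_n\vb_n)\in G_0 .
\]
The map $B\mapsto(\va,A)$ is a $\Gamma_0$-equivariant diffeomorphism onto $\RR_{>0}^d\times G_0$, and
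\begin{equation}\label{siegel}
dB=\zeta(2)\cdots\zeta(n)\,d\va\,d\mu_0(A).
\end{equation}
Indeed, by Siegel's volume formula (see \cite[Section 3]{Marklof}) the first $n$ columns contribute $\zeta(2)\cdots\zeta(n)a_d^{n-1}da_d\,d\mu_0$. The last column $\vb_d=-a_d^{-1}\sum_{j\leq n}a_j\vb_j$ contributes $a_d^{1-n}da_1\cdots da_n$.

Let $P_\kappa$ be the homogeneous part of degree $d$ of $F_\kappa$. Expanding \eqref{Fkappa} along the last row gives
\begin{equation}\label{PF}
F_\kappa(B)=P_\kappa(B)-\sum_{j=1}^d a_j,\qquad P_\kappa(B)=\sum_{j=1}^d a_j\,\vk_j\vb_j=\Pi(\va)\tr(\kappa A).
\end{equation}
We call $\kappa$ \emph{admissible} if $\vk_1,\ldots,\vk_d$ are distinct. Part (i) of the next lemma is Kannan's formula \cite{Kannan}. The argument, by maximal lattice free simplices, is that of Scarf and Shallcross \cite{SS}; compare \cite[Sections 6 and 7]{Marklof}.

\begin{lem}\label{lemDet}
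{\rm(i)} If $B$ is primitive and all coefficients of $\va=\va(B)$ are at least $2$, then $F(\va)+\sum a_j=\Pi(\va)\rho(A(B))$. Hence $F(\va)=F_\kappa(B)$ whenever $\rho(A(B))=\tr(\kappa A(B))$.

{\rm(ii)} Every compact subset of $G_0$ is covered by finitely many of the closed sets $\scrC_\kappa=\{A:\rho(A)=\tr(\kappa A)\}$ with $\kappa$ admissible.
\end{lem}

\begin{proof}
Let $B$ be real with $\va=\va(B)\in\RR^d_{>0}$, and let $A=A(B)$. Call $\vw\in\RR^d$ \emph{free} if no $\vk\in\ZZ^n$ satisfies $\vk B<\vw$, strictly in every coordinate. Since $\vk B\cdot\va=0$, this inequality says that $R=\vw\cdot\va/\Pi(\va)$ is positive and that $\Pi(\va)^{-1}(a_1w_1,\ldots,a_nw_n)-\vk A$ lies in the interior of $R\Delta$. Therefore
\begin{equation}\label{maxfree}
\Pi(\va)\rho(A)=\max\{\vw\cdot\va:\vw\text{ free}\}.
\end{equation}
The maximum is attained because the free vectors form a closed set invariant under $\ZZ^nB$.

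If $B$ is primitive, rounding up the coordinates of a free vector keeps it free. An integer vector $\vw$ is free exactly when $\vw\cdot\va$ is not a combination of the $a_j$ with positive integer coefficients. This proves (i).

For (ii), let $\vw$ be a maximizer in \eqref{maxfree}. No coordinate of $\vw$ can be increased, and only finitely many $\vk$ satisfy $\vk B<\vw+(1,\ldots,1)$. So for each $j$ there is $\vk_j$ with $(\vk_jB)_j=w_j$ and $(\vk_jB)_i<w_i$ for $i\neq j$. These vectors are distinct, and after translating $\vw$ we have $\vk_d=\vnull$. Then $\vw\cdot\va=P_\kappa(B)$, so that $\rho(A)=\tr(\kappa A)$. Finally $\vk_jA\in\rho(A)(\Delta-\Delta)$, which bounds $\kappa$ on compact sets.
\end{proof}

Two different sets $\scrC_\kappa$ meet in a null set, since a non-zero linear form vanishes only on a null subset of $G_0$. By (ii), the interiors $\scrC_\kappa^\circ$ therefore form a locally finite disjoint family whose union has full measure, and $\scrC_\kappa\setminus\scrC_\kappa^\circ$ is null. Also $\gamma\scrC_\kappa=\scrC_{\kappa\gamma^{-1}}$ for $\gamma\in\Gamma_0$. For $\kappa\neq 0$ the function $\tr(\kappa A)$ is real analytic and non-constant, so it maps $\mu_0$ on any compact set to an absolutely continuous measure. This justifies the definitions of type and of $\psi_\kappa$.

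Most of the paper is devoted to the following counting theorem.

\begin{thm}\label{thmCount}
Let $d\geq5$ and let $\kappa$ be admissible. Let $W$ be a smooth function on the real $n\times d$ matrices with compact support in $\{P_\kappa\neq0\}$. Let $\fJ$ be the (smooth) density of the image of $W(B)\,dB$ under $P_\kappa$. There is $\vartheta>0$ such that, uniformly for $N\in\ZZ$ and $X\geq1$,
\[
\sum_{\substack{B\text{ \rm primitive}\\ F_\kappa(B)=N}}W\bigg(\frac BX\bigg)=X^{n^2-1}\bigg(\frac{\fS_\kappa(N)\,\fJ(N/X^d)}{\zeta(2)\cdots\zeta(d)}+O(X^{-\vartheta})\bigg).
\]
\end{thm}

We may assume that $X$ is large and $|N|\asymp X^d$. We may also add the same vector to all the $\vk_j$, permute the indices $j$, and replace $(B,\vk_j)$ by $(\gamma B,\vk_j\gamma^{-1})$ with $\gamma\in\Gamma_0$. These operations change $F_\kappa$ at most by a sign. Together with a partition of unity they reduce the theorem to the case
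\begin{equation}\label{normal}
\vk_d=\vnull,\qquad \vk_2,\ldots,\vk_n\text{ have first entry }0,\qquad \frac{\partial P_\kappa}{\partial B_{1d}}\neq0\text{ on }\supp W.
\end{equation}
To see this, fix $B$ with $P_\kappa(B)\neq0$, and let $g$ be the matrix in \eqref{Fkappa} without the terms $-1$. Choose a primitive column $\vu\in\ZZ^n$ with $\vk_j\vu=0$ for all $j\geq2$. If $\vk_j\vu=0$, the derivative of $P_\kappa$ as $\vb_j$ moves in the direction $\vu$ is $\det g$ times the $j$th coordinate of $g^{-1}\binom{\vu}{0}$. If this is non-zero for some $j\geq2$, translate by $-\vk_j$ and interchange $j$ and $d$. Otherwise $\binom{\vu}{0}$ is a multiple of the first column of $g$, so $\vk_1\vu=0$, and we do the same with $j=1$. Finally choose $\gamma$ with $\gamma\vu=\ve_1$.

The following notation is in force until the end of Section \ref{secFive}. Let $(x_1,\ldots,x_d)$ be the first row of $B$, let $B'$ consist of the other rows, and let $\vb_1'$ be the first column of $B'$. Write the matrix in \eqref{Fkappa} as
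\[
\begin{pmatrix}\vx&x_d\\ M&\vy\end{pmatrix},\qquad \vx=(x_1,\ldots,x_n),\qquad M=(\vc_1,\ldots,\vc_n).
\]
By \eqref{normal}, $M$ and $\vy$ depend only on $\omega=(x_1,B')$, and the last entry of $\vy$ is $-1$. Put $D=\det M$, and let $\Phi$ be the adjugate of $M$. Changing the signs of $F_\kappa$ and $N$ if necessary, we have
\begin{equation}\label{bilinear}
F_\kappa(B)=\vx\Phi\vy-x_dD .
\end{equation}
On the support of $W(B/X)$ we have $|D|\asymp X^n$. Taking $\supp W$ small, and interchanging the indices $2$ and $3$ if needed, we may assume $D>0$ there.

\section{Divisors of minors}\label{secDiv}

In this section $\omega$ is uniformly distributed among the integer points with entries at most a fixed multiple of $X$. All probabilities $\PP$ and expectations $\EE$ are restricted to the event $D\neq0$. We write $\fd_j(S)$ for the greatest common divisor of the $j\times j$ minors of a matrix $S$, with $\fd_0=1$, and put
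\[
t=\fd_1(\vc_1),\qquad \fd=\fd_n(M,\vy),\qquad f_0=\fd_{n-1}(M).
\]

The columns $\vc_1,\ldots,\vc_n,\vy$ are independent. Each of $\vc_2,\ldots,\vc_n,\vy$ ranges over the integer points of a box in a hyperplane $\ell=-1$, where $\ell$ is an integer linear form depending on the column. The same is true of $\vc_1$ if the first entry of $\vk_1$ is zero, and then $t=1$. Otherwise $\vc_1$ ranges over $\asymp X^n$ points of size $O(X)$. As $n\geq4$, in both cases
\begin{equation}\label{tmoment}
\EE\,t^{11/4}\ll1 .
\end{equation}
Each column lies in a given linear hyperplane, or in a given affine subspace of codimension two, with probability $O(1/X)$.

Put $Y=X^{1/(4n^2)}$ and $\delta=1/(8n^3)$. A sublattice of $\ZZ^n$ is \emph{exceptional} if it has index at least $X^2/Y$ and contains $n-2$ linearly independent vectors of length at most $Y$.

\begin{lem}\label{lemColumn}
Let $\vc$ be one of $\vc_2,\ldots,\vc_n,\vy$. Let $L\subset\ZZ^n$ be a lattice that contains $\lambda\ZZ^n$ and $r$ linearly independent vectors of length $O(X)$. Suppose its index is $K=\beta\lambda^{n-r+1}$ with $1\leq\beta\leq\lambda$.
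\begin{enumerate}
\item[(i)] If $r<n$, then $\PP(\vc\in L)\ll(\beta\lambda)^{-1}$.
\item[(ii)] If $r=n$, then $\PP(\vc\in L)\ll\beta^{-2/3}\lambda^{-1/2}$.
\item[(iii)] If $r=n$ and $L$ is not exceptional, then $\PP(\vc\in L)\ll K^{-1/2-\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $L$ meets $\{\ell=-1\}$. Then $\ell(L)=\ZZ$, so $L\cap\ker\ell$ has index $K$ in $\ZZ^n\cap\ker\ell$. Its successive minima $h_1\leq\dots\leq h_{n-1}$ satisfy $1\leq h_i\ll\lambda$ and $\prod h_i\asymp K$. Counting points in a coset of this lattice, and then counting all points of $L$ of length $O(X)$, we obtain the two bounds
\begin{equation}\label{twobounds}
\PP(\vc\in L)\ll\prod_i\min(h_i,X)^{-1},\qquad \PP(\vc\in L)\ll\frac XK\max\Big(1,\frac\lambda X\Big)^{n-r}.
\end{equation}
Part (i) follows from the first bound if $\lambda\leq X$, and from the second if $\lambda>X$.

Let $r=n$. Distinguishing whether none, one or several of the $h_i$ exceed $X$, we get
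\[
\PP(\vc\in L)\ll\min\bigg(\frac1{\min(\beta,X)\min(\lambda,X)},\ \frac X{\beta\lambda}\bigg).
\]
This is at most $\beta^{-1}\lambda^{-1/2}$ if $\beta\leq X$, and at most $(\beta\lambda)^{-2/3}$ if $\beta>X$. This proves (ii).

For (iii) note that $K\ll X^n$, so $K^\delta\ll Y^{1/2}$. If $K<X^2/Y$, the first bound in \eqref{twobounds} gives $O(1/\min(K,X))$. If $K>X^2Y$, the second gives $O(K^{-1/2}Y^{-1/2})$. In the remaining range $h_{n-2}>Y$, and the first bound gives $O(1/K+1/(XY))$. Each of these is $O(K^{-1/2-\delta})$.
\end{proof}

We now expose the columns one at a time, in the spirit of Ekedahl's sieve \cite{Ekedahl}.

\begin{lem}\label{lemMoment}
Let $\vc_0$ be a function of $\vc_1$ with values in $\ZZ^n$ of length $X^{O(1)}$. Then
\[
\EE\Big[\one_{\vc_0\notin\RR\vc_1}\;t^{3/2}\,\fd_n(\vc_0,M)^{1/2+\delta}\,\fd_{n-1}(\vc_0,M)\Big]\ll X^\epsilon .
\]
\end{lem}

\begin{proof}
Put $S_r=(\vc_0,\ldots,\vc_r)$. When $\vc_0\notin\RR\vc_1$ is expanded in the basis $\vc_1,\ldots,\vc_n$, some $\vc_j$ with $j\geq2$ occurs. The argument is the same for each $j$, so we restrict to the event that $S_{n-1}$ has rank $n$.

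{\bf Step 1: One more column.} Let $2\leq r\leq n$, and condition on $S_{r-1}$, which has rank $r$. Choose a basis $\vu_1,\ldots,\vu_n$ of $\ZZ^n$ such that the columns of $S_{r-1}$ generate the same lattice as $d_1\vu_1,\ldots,d_r\vu_r$, with $d_1\mid\dots\mid d_r$. The ratios
\[
\alpha=\frac{\fd_r(S_r)}{\fd_{r-1}(S_{r-1})},\qquad \beta=\frac{\fd_{r-1}(S_r)}{\fd_{r-2}(S_{r-1})}
\]
are integers with $\alpha\mid d_r$ and $\beta\mid d_{r-1}$. So there are $O(X^\epsilon)$ possibilities for them. Put $\lambda=\operatorname{lcm}(\alpha,\beta)$. The minors involving $\vc_r$ show that $\vc_r$ lies in
\[
L=\Big\{\sum z_i\vu_i:\ \beta\mid z_{r-1},\ \ \lambda\mid z_i\text{ for }i\geq r\Big\}.
\]
This lattice has index $\beta\lambda^{n-r+1}$ and also contains the columns of $S_{r-1}$. If the pair $(\alpha,\beta)$ occurs at all, $L$ thus contains $r$ independent vectors $\vc_1,\ldots,\vc_r$ of length $O(X)$, and Lemma \ref{lemColumn} applies.

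{\bf Step 2: The columns before the last.} For $r<n$, Lemma \ref{lemColumn}(i) bounds the conditional expectation of $\alpha\beta$ by $O(X^\epsilon)$. Put $\fd'=\fd_{n-1}(S_{n-1})$ and $\fd''=\fd_{n-2}(S_{n-1})$. Since $\fd_1(S_1)\leq t$, induction and \eqref{tmoment} give
\begin{equation}\label{before}
\EE\big[t^{7/4}\fd'\fd''\big]\ll X^\epsilon .
\end{equation}

{\bf Step 3: Exceptional lattices.} Let $\scrX$ be the event that $\vc_1,\vc_2,\vc_3$ lie in a common exceptional lattice. Let $K$ be its index, and let $V$ be the span of $n-2$ independent vectors in it of length at most $Y$. Let $\langle\vc,\vc'\rangle$ be the determinant of these vectors together with $\vc,\vc'$. The numbers $\langle\vc_i,\vc_j\rangle/K$, $i,j\leq 3$, are integers of size $O(Y^{n-1})$, and
\[
\langle\vc_2,\vc_3\rangle\vc_1+\langle\vc_3,\vc_1\rangle\vc_2+\langle\vc_1,\vc_2\rangle\vc_3\in V .
\]
So either $\langle\vc_1,\vc_2\rangle=0$, or a non-trivial combination of $\vc_1,\vc_2,\vc_3$ with integer coefficients $O(Y^{n-1})$ lies in $V$. For given $V$ and given coefficients, either event has probability $O(1/X)$. Hence $\PP(\scrX)\ll Y^{2n^2}/X=X^{-1/2}$.

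{\bf Step 4: The last column.} For $r=n$ we need the conditional expectation of $(\alpha\fd')^{1/2+\delta}\beta\fd''$. Note that $\beta\leq\fd'$, $\fd''\leq\fd'$ and $\alpha\fd'\leq|D|$, and that $\scrX$ does not involve $\vc_n$. Outside $\scrX$, Lemma \ref{lemColumn}(iii) gives the bound $X^\epsilon\fd'\fd''$. On $\scrX$, part (ii) gives
\[
X^{n\delta+\epsilon}(\fd')^{5/6}\fd''\leq X^{n\delta+\epsilon}(\fd'\fd'')^{11/12}.
\]
The lemma follows from \eqref{before}, H\"older's inequality and $n\delta<1/24$.
\end{proof}

\begin{lem}\label{lemDiv}
For integers $s\geq1$, and for $1\leq Q\leq X$,
\[
\PP(s\mid D)\ll X^\epsilon s^{-1/2-\delta},\qquad \EE\big[t^{3/2}\one_{s\mid\fd}\big]\ll X^\epsilon s^{-1-\delta},\qquad \PP(\fd>Q)\ll X^\epsilon Q^{-1/2}.
\]
\end{lem}

\begin{proof}
We may assume $s\ll X^n$. Apply Lemma \ref{lemMoment} with $\vc_0=s\ve_j$, where $\ve_j\notin\RR\vc_1$. If $s\mid D$, then $s\mid\fd_n(\vc_0,M)$, which gives the first bound.

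If $s\mid\fd$, then $s\mid D$ and $\Phi\vy\equiv\vnull\bmod s$. For fixed $M$, this congruence defines a lattice of index at least $s/(s,f_0)$ containing $\vc_1,\ldots,\vc_n$. By Lemma \ref{lemColumn}(ii) with $\beta=1$, it holds with probability $O(((s,f_0)/s)^{1/2})$. Since $(s,f_0)$ divides $\fd_{n-1}(\vc_0,M)$, the second bound follows.

For the third, condition on $\vy$, take $\vc_0=\vy$, and use $\PP(\vy\in\RR\vc_1)\ll1/X$.
\end{proof}

\section{Local densities}\label{secLoc}

For fixed $\omega$, the polynomial \eqref{bilinear} is affine linear in $x_2,\ldots,x_d$. Let $f$ be the greatest common divisor of the coefficients $(\Phi\vy)_2,\ldots,(\Phi\vy)_n,D$. Since $\fd=\gcd(\Phi\vy,D)$ and $M\Phi\vy=D\vy$, we have $\fd\mid f\mid t\fd$.

We now allow $\omega$ to have entries in $\ZZ_p$, and write $\PP_p,\EE_p$ for Haar probability and expectation. A subscript $p$ on $f,t,\fd$ or another integer denotes its $p$-part. Restrict Haar measure in $(x_2,\ldots,x_d)\in\ZZ_p^n$ to the set where $B$ has rank $n$ modulo $p$. Let $\sigma_p(\omega,N)$ be the density at $N$ of the image of this measure under $F_\kappa$. Then
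\begin{equation}\label{avloc}
\EE_p\,\sigma_p(\omega,N)=\sigma_{\kappa,p}(N)\prod_{j=2}^d(1-p^{-j}).
\end{equation}

On each residue class of $(x_2,\ldots,x_d)$ modulo $p$, the polynomial $F_\kappa$ is uniformly distributed on a class modulo $pf_p$. Hence $\sigma_p(\omega,N)$ depends only on $\omega$ and $N$ modulo $pf_p$, and
\begin{equation}\label{sigbound}
\sigma_p(\omega,N)\leq f_p\one_{\fd_p\mid N}\leq t_p\,(\fd,N)_p .
\end{equation}
If $p\nmid fN$ then $\sigma_p(\omega,N)=1$, because the rank condition is automatic.

Suppose that $B'$ has rank $n-1$ and $\vb_1'\not\equiv\vnull$ modulo $p$. The quotient of $\ZZ_p^d$ by the rows of $B'$ is then $\ZZ_p^2$, and the first row of $B$ is uniformly distributed in it. In suitable coordinates $(\xi_1,\xi_2)$ we have $F_\kappa=\fd_p\xi_1$, and the rank condition is $(\xi_1,\xi_2)\not\equiv\vnull\bmod p$. In this case, therefore,
\begin{equation}\label{siggen}
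\sigma_p(\omega,N)=\fd_p\big(\one_{\fd_p\mid N}-p^{-1}\one_{p\fd_p\mid N}\big).
\end{equation}

As in the proof of Lemma \ref{lemColumn}, each column of $(M,\vy)$ lies in a given lattice $L$ of index $p^c$ with probability $0$ or $p^{-c}$. (For $\vc_1$, apply the argument to $(x_1,\vc_1)$ and $\ZZ_p\oplus L$.) There are $O(p^{(n-1)c})$ such lattices, and $n-1\geq3$. Hence
\begin{equation}\label{joint}
\PP_p(p^a\mid\vb_1',\ p^c\mid\fd)\ll p^{-c}\min(p^{-c},p^{-3a}).
\end{equation}
Note also that $t\mid\vb_1'$.

\begin{lem}\label{lemSigma}
The density $\sigma_{\kappa,p}$ is continuous and positive, and $\sigma_{\kappa,p}=1+O(p^{-2})$.
\end{lem}

\begin{proof}
By \eqref{joint}, $t_p\fd_p$ is integrable. Continuity follows from \eqref{sigbound} by dominated convergence.

A hyperplane $\ell=-1$ in $\FF_p^n$ lies in no proper linear subspace. So we can choose $\vb_1'\not\equiv\vnull$, and then $\vc_2,\ldots,\vc_n$ in turn, such that $p\nmid D$. For such $\omega$, \eqref{siggen} is at least $1/2$. This proves positivity.

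Consider the set of $\omega$ with $p\mid\vb_1'$, or $p^2\mid\fd$, or $B'$ of rank less than $n-1$ modulo $p$. It has measure $O(p^{-3})$. By \eqref{sigbound} and \eqref{joint} it contributes $O(p^{-2})$ to \eqref{avloc}. Next, all but $O(1)$ of the $p^{n-1}+O(p^{n-2})$ hyperplanes of $\FF_p^n$ contain the $n+1$ columns with probability exactly $p^{-n-1}$. Pairs of hyperplanes contribute $O(p^{-4})$ in total. Thus $\PP_p(p\mid\fd)=p^{-2}+O(p^{-3})$, and \eqref{siggen} gives
\[
\EE_p\,\sigma_p(\omega,N)=(1-p^{-1}\one_{p\mid N})+p^{-2}\cdot p\,\one_{p\mid N}+O(p^{-2})=1+O(p^{-2}).\qedhere
\]
\end{proof}

For integer $\omega$ with $D\neq0$, put $\sigma(\omega,N)=\prod_p\sigma_p(\omega,N)$. Note that $\omega$ has $n^2$ entries.

\begin{lem}\label{lemAverage}
Let $W_0$ be a function on $\RR^{n^2}$ with bounded support and bounded $C^1$ norm, such that $W_0(\omega/X)=0$ when $D=0$. There is $\vartheta>0$ such that, for $0<|N|\ll X^d$,
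\[
X^{-n^2}\sum_\omega W_0\Big(\frac\omega X\Big)\sigma(\omega,N)=\frac{\fS_\kappa(N)}{\zeta(2)\cdots\zeta(d)}\int W_0+O(X^{-\vartheta}).
\]
The implied constant depends on $W_0$ only through the two bounds.
\end{lem}

\begin{proof}
Put $h=f\cdot\gcd(\vb_1',N)$, and write $\sigma_p(\omega,N)=(1-p^{-1}\one_{p\mid N})(1+r_p)$. By the discussion above, $r_p=0$ unless $p\mid h$. Moreover $|r_p|\leq2t_p(\fd,N)_p$ and $|r_p|\leq 2h_p$. Therefore
\[
\sigma(\omega,N)=\frac{\varphi(|N|)}{|N|}\sum_{q\mid h}E_q(\omega),\qquad E_q=\prod_{p^j\|q}r_p\one_{p^j\|h}.
\]
The function $E_q$ has period $q^2$ and is $O(q^{1+\epsilon})$. Let $\overline{E_q}$ be its mean value, and let $Q=X^{1/10}$. Splitting into residue classes, the terms $q\leq Q$ give
\[
\frac{\varphi(|N|)}{|N|}\sum_{q\leq Q}\overline{E_q}\int W_0+O(X^{-1/2}).
\]

The terms $q>Q$ contribute $O(X^\epsilon\,\EE[t\,(\fd,N)\one_{h>Q}])$. Summing the second bound of Lemma \ref{lemDiv} over $s\mid N$ gives $\EE[(t\,(\fd,N))^{1+\delta}]\ll X^\epsilon$. If $h>Q$, then one of $t$, $\fd$, $\gcd(\vb_1',N)$ exceeds $Q^{1/3}$, which has probability $O(X^\epsilon Q^{-1/6})$. By H\"older's inequality these terms are bounded by a negative power of $X$.

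Finally, \eqref{joint} shows that $\EE_p[h_p^{1/16}|r_p|]$ is $O(1)$ for $p\mid N$ and $O(p^{-9/8})$ for $p\nmid N$. Hence $\sum_qq^{1/16}|\overline{E_q}|\ll X^\epsilon$, and we may complete the sum over $q$. The completed sum, multiplied by $\varphi(|N|)/|N|$, is the product over $p$ of \eqref{avloc}.
\end{proof}

\section{Kloosterman sums}\label{secKl}

We now prove Theorem \ref{thmCount} for $d\geq6$. All the estimates of this section hold for $d\geq5$. Fix $x_1$ and $M$ with $D\asymp X^n$. There are $O(X^{n^2-n+1})$ such choices. It therefore suffices to bound the error for fixed $(x_1,M)$ by $O(X^{n-2-\vartheta})$ on average.

{\bf Step 1: Primitivity.} Let $U$ consist of the first $n-1$ rows of $M$. Let $\chi(\vy)$ be the indicator of the condition that $B'$ has rank $n-1$ modulo every $p\mid N$. If $U$ has rank at most $n-3$ modulo some such prime, then $\chi=0$. Otherwise $\chi$ says that $\vy$ avoids one hyperplane modulo each $p\mid N$ at which $U$ has rank $n-2$. These primes divide $D$. Hence
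\begin{equation}\label{chi}
\chi(\vy)=\sum_\vth\chi_\vth\,e(\vth\vy),\qquad \sum_\vth|\chi_\vth|\ll X^\epsilon,\qquad (N,D)\,\vth\in\ZZ^n .
\end{equation}

Let $\nu(\vx,\vy)=1$ if $x_d=(\vx\Phi\vy-N)/D$ is an integer and the resulting $B$ is primitive, and $\nu(\vx,\vy)=0$ otherwise. A solution is primitive exactly when $\chi(\vy)=1$ and, for each $p\mid N$, the first row of $B$ is not in the row space of $B'$ modulo $p$. Let $m\mid N$ be squarefree and $\chi(\vy)=1$. A row that lies in this space modulo $m$ is uniquely of the form $\vbet B'+m(\vx^*,x_d^*)$ with $\vbet\in\{0,\ldots,m-1\}^{n-1}$. Thus, with $\mu$ the M\"obius function,
\begin{gather*}
\nu=\chi\sum_{m\mid N}\mu(m)\,\nu_m,\\
\nu_m(\vx,\vy)=\#\big\{(\vbet,\vx^*):\ \vx=\vbet U+m\vx^*,\ \ \vx^*\Phi\vy\equiv N/m\bmod D\big\}.
\end{gather*}

{\bf Step 2: Fourier expansion.} Recall that $f_0$ is the greatest common divisor of the entries of $\Phi$; it divides $D$. If $f_0\nmid N/m$, then $\nu_m=0$. Otherwise put $\Phi_0=\Phi/f_0$, $D_0=D/f_0$ and $N_0=N/(mf_0)$.

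For $q\mid D_0$ let $H_q\subset\TT^n$ be the group of columns $\vz=\Phi_0\vy_0/q$, and $H_q'\subset\TT^n$ the group of rows $\vz'=\vx_0\Phi_0/q$, where $\vx_0,\vy_0\in\ZZ^n$. These groups have the same order, which is at least $q$. Since $\Phi_0/q=(D_0/q)M^{-1}$, the vectors $M\vz$ and $\vz'M$ are integral. The class $\xi(\vz,\vz')=\vx_0\Phi_0\vy_0\bmod q$ is well defined. For $(r,q)=1$,
\[
e\Big(\frac{r\,\vx^*\Phi_0\vy}q\Big)=\frac1{|H_q|}\sum_{\vz\in H_q}\sum_{\vz'\in H_q'}e\Big(\vx^*\vz+\vz'\vy-\frac{\bar r\,\xi(\vz,\vz')}q\Big),
\]
because the sum over $\vz'$ forces $\vz=r\Phi_0\vy/q$. Detecting $\vx\equiv\vbet U\bmod m$ by characters and summing over $\vbet$ gives, for $\vz_0\in H_q$,
\[
\sum_{(\vbet,\vx^*):\ \vx=\vbet U+m\vx^*}e(\vx^*\vz_0)=\frac1m\sum_{\substack{\vz\in\TT^n:\ m\vz=\vz_0\\ U\vz\in\ZZ^{n-1}}}e(\vx\vz).
\]
Let $\scrG_q$ be the group of $\vz\in\TT^n$ with $m\vz\in H_q$ and $U\vz\in\ZZ^{n-1}$. Detecting the congruence modulo $D_0$ by additive characters, we obtain
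\begin{equation}\label{fourier}
\nu_m(\vx,\vy)=\frac1{mD_0}\sum_{q\mid D_0}\frac1{|H_q|}\sum_{\vz\in\scrG_q}\sum_{\vz'\in H_q'}S\big(N_0,\xi(m\vz,\vz');q\big)\,e(\vx\vz+\vz'\vy),
\end{equation}
where $S(a,b;q)=\sum_{r\bmod q}^*e((ar+b\bar r)/q)$ is the Kloosterman sum.

Let $V(\vx,\vy)$ be the value of $W(B/X)$ at the real number $x_d=(\vx\Phi\vy-N)/D$. It is a smooth function of $x_2/X,\ldots,x_n/X$ and $y_1/X,\ldots,y_{n-1}/X$, with bounded support and bounded derivatives. We have to evaluate $\sum V\nu$, where the sum is over these $2n-2$ variables.

{\bf Step 3: The main term.} Keeping only the terms with $z_2=\dots=z_n=0$ in \eqref{fourier} replaces $\nu$ by its mean value over $x_2,\ldots,x_n$. By the Chinese remainder theorem this mean value is a product of $p$-adic measures. The change of variable from $x_d$ to $F_\kappa$ shows that the factor at $p$ is $\sigma_p(\omega,N)/D_p$. By Poisson summation, the contribution of these terms for all $(x_1,M)$ is therefore
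\[
\sum_\omega\frac{\sigma(\omega,N)}D\int V\,dx_2\cdots dx_n+O(1).
\]
Lemma \ref{lemAverage} applies with $W_0(\omega/X)=XD^{-1}\int V\,dx_2\cdots dx_n$. Since $D=|\partial F_\kappa/\partial x_d|$ and $F_\kappa(B)/X^d=P_\kappa(B/X)+O(1/X)$, we have $\int W_0=\fJ(N/X^d)+O(1/X)$. This is the main term of Theorem \ref{thmCount}.

{\bf Step 4: The error term.} Put $\widehat V(\vz,\vz')=\sum V(\vx,\vy)e(\vx\vz+\vz'\vy)$. By \eqref{chi} it remains to bound, for each $m$ and with the worst choice of $\vth$ for each $M$,
\begin{equation}\label{error}
\scrE=\frac1{mD_0}\sum_{q\mid D_0}\frac1{|H_q|}\sum_{\substack{\vz\in\scrG_q\\(z_2,\ldots,z_n)\neq\vnull}}\sum_{\vz'\in H_q'}S\big(N_0,\xi(m\vz,\vz');q\big)\,\widehat V(\vz,\vz'+\vth).
\end{equation}
We have $\widehat V\ll X^{2n-2}$. Moreover $\widehat V(\vz,\vz'+\vth)$ is smaller than any power of $X$ unless
\begin{equation}\label{support}
\|z_j\|\leq X^{\epsilon-1}\quad(j\geq2),\qquad \|z_j'+\theta_j\|\leq X^{\epsilon-1}\quad(j\leq n-1).
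\end{equation}
There are $O(X^{1+\epsilon})$ such $\vz'$, since for suitable representatives the integer vectors $\vz'M$ lie within $O(X^\epsilon)$ of a segment of length $O(X)$.

Represent $\vz$ with $0\leq z_1<1$ and $|z_j|\leq X^{\epsilon-1}$ for $j\geq 2$, and put $\vv=M\vz$. Then $\vv$ belongs to the set $\scrT$ of points of $\ZZ^{n-1}\times m^{-1}\ZZ$ within $O(X^\epsilon)$ of the segment $[\vnull,\vc_1]$. This set depends only on $m$ and $\vc_1$, and it has $O(mX^{1+\epsilon})$ elements. The terms in \eqref{error} have $\vv\notin\RR\vc_1$.

Weil's bound \cite[Corollary 11.12]{IK} gives
\begin{equation}\label{weil}
\frac{|S(N_0,\xi;q)|}{|H_q|}\ll X^\epsilon\Big(\frac{q}{(N,q)}\Big)^{-1/2}.
\end{equation}
Put $\vc_0=Nm\vv\in N\ZZ^n$. The order of $Nm\vz=M^{-1}\vc_0$ in $\TT^n$ is $D/\fd_n(\vc_0,M)$. As $qm\vz=\vnull$ in $\TT^n$, it follows that
\begin{equation}\label{order}
\frac q{(N,q)}\geq\frac D{\fd_n(\vc_0,M)}.
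\end{equation}
Since $f_0\mid N$, we also have $f_0\mid\fd_{n-1}(\vc_0,M)$. Altogether
\begin{equation}\label{errorbound}
\scrE\ll\frac{X^{n/2+\epsilon}}{mX}\sum_{\vv\in\scrT\setminus\RR\vc_1}\fd_n(\vc_0,M)^{1/2}\,\fd_{n-1}(\vc_0,M)+O(X^{-1}).
\end{equation}
Enumerate $\scrT$ for each $\vc_1$, and apply Lemma \ref{lemMoment} to the $i$th element for each $i$. This gives $\EE|\scrE|\ll X^{n/2+\epsilon}$. For $n\geq5$ we have $n/2\leq n-2-\frac12$, so Theorem \ref{thmCount} is proved for $d\geq6$.

\section{Five variables}\label{secFive}

Let $n=4$. We have shown that $\EE|\scrE|\ll X^{2+\epsilon}$, and we need to save a small power of $X$. We shift $\vz$ along a short progression and show that the resulting sums of Kloosterman sums are rarely large. This is a form of the shifting method of Vinogradov and Karatsuba, as developed in \cite{FI}, \cite{FM}, \cite{KMS}. The sums for a single $M$ are too short for that method, and we use the average over $M$ to make up the difference.

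For squarefree $q$ put $\Kl(u;q)=q^{-1/2}S(1,u;q)$. This is real and $O(q^\epsilon)$, and $|\Kl(0;p)|=p^{-1/2}$. We use the following theorem of Kowalski, Michel and Sawin \cite[Theorem 4.5]{KMS}; it is their bound for $\Sigma_I$, in rank two with trivial characters. \emph{For each $l\geq2$ there is a subvariety $\scrW\subset\mathbb A^{2l}$, defined over $\ZZ$ and of codimension at least $(l-1)/2$, such that for all large primes $p$ and all $\vj\in\FF_p^{2l}\setminus\scrW(\FF_p)$,}
\begin{equation}\label{kms}
\sum_{r\in\FF_p}\sum_{s\in\FF_p^\times}\prod_{i=1}^{2l}\Kl\big(s(r+j_i);p\big)\ll_lp .
\end{equation}
(The convention for $\Kl(0;p)$ affects only $O(p)$ bounded terms.)

Let $J=\lfloor X^{\eta_1}\rfloor$, where $\eta_1>0$ is a sufficiently small absolute constant. Fix $l$ with $J^{(l-1)/4}\geq X^5$.

\begin{lem}\label{lemLarge}
Let $q\ll X^4$ be squarefree. There are $O(X^4J^4)$ pairs $(u,u^*)$ modulo $q$ with
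\begin{equation}\label{large}
\Big|\frac1J\sum_{j=1}^J\Kl(u+ju^*;q)\Big|>J^{-1/l}.
\end{equation}
\end{lem}

\begin{proof}
For $\vj\in\{1,\ldots,J\}^{2l}$ let $q_\vj$ be the product of the primes $p\mid q$ with $\vj\in\scrW(\FF_p)$. The sum $\sum_{u,u^*}\prod_i\Kl(u+j_iu^*;q)$ factors over $p\mid q$. Each factor is $O(p^2)$. If $p\nmid q_\vj$, it is $O(p)$, by \eqref{kms} for $u^*\neq0$ and trivially for $u^*=0$. So the sum is $O(q^{1+\epsilon}q_\vj)$.

If $q_\vj>J$, then $q_\vj$ has a divisor $s>J^{1/2}$ that is either prime or at most $J$. A variety over $\FF_p$ of dimension $k$ and bounded degree has $O(H^k)$ points in a box of side $H\leq p$. With the Chinese remainder theorem, this shows that the proportion of $\vj$ with $s\mid q_\vj$ is $O(X^\epsilon\min(s,J)^{-(l-1)/2})=O(X^{\epsilon-5})$. Hence
\[
\sum_{u,u^*}\Big|\frac1J\sum_{j}\Kl(u+ju^*;q)\Big|^{2l}\ll X^{4+\epsilon}J,
\]
and the lemma follows from Markov's inequality.
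\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCount} for $d=5$]
Let $Z=X^\eta$, where $\eta>0$ is so small that every factor $Z^{O(1)}$ below is at most $J^{1/(2l)}$. The exponents in the factors $J^{O(1)}$ are absolute. We call a part of \eqref{error} \emph{negligible} if its mean absolute value is $O(X^{2-\vartheta})$ for some $\vartheta>0$.

{\bf Step 1: Remove degenerate terms.} If $q<D/Z$ or $(N,D)>Z$, then $\fd_4(\vc_0,M)>Z$, by \eqref{order} and $N\mid\vc_0$. These terms are negligible, thanks to the extra exponent $\delta$ in Lemma \ref{lemMoment}. For the other terms $f_0\leq Z$, and \eqref{weil} bounds their sum by $O(X^{2+\epsilon}Z^2)$. So we may discard any set of $(x_1,M)$ of probability $O(Z^{-3})$.

Let $c=\vk_1\vb_1-1$ be the last entry of $\vc_1$, and recall that $\vk_1\neq\vnull$. We may assume:
\begin{enumerate}
\item[(a)] $t\leq Z^3$ and $|c|\geq XZ^{-3}$;
\item[(b)] no non-zero integer vector of length at most $X^{1/8}$ is orthogonal to $\vc_1$;
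\item[(c)] $s^2\nmid D$ for all $s>Z^{2/\delta}$.
\end{enumerate}
For (c) we have summed the first bound of Lemma \ref{lemDiv} over the squares $s^2$. At most $mt$ elements of $\scrG_q$ have $z_2=z_3=z_4=0$. Adding them to \eqref{error} makes a negligible difference, so from now on $\vz$ runs over the whole group $\scrG_q$.

Write $q=q_1q_2$, where $q_1$ is the product of the primes $p\mid q$ with $p\,\|\,D$ and $p\nmid N$. Then $D/q_1\leq Z^{O(1)}$, and $D/q_1$ is coprime to $q_1$.

{\bf Step 2: Shift.} If $m>J^2$, put
\[
\vv^*=\ve_4,\qquad \vz^*=\frac{D}{mq_1}M^{-1}\vv^* .
\]
If $m\leq J^2$, use Dirichlet's theorem to choose an integer $1\leq v\leq J^8$ such that all coordinates of $(v/c)(x_1,\vc_1)$ are within $J^{-2}$ of an integer. Let $\vv^*$ be the integer vector nearest to $(v/c)\vc_1$, and put
\[
\vz^*=\frac D{q_1}M^{-1}\vv^* .
\]
In both cases $\vv^*$ depends only on $m$ and $(x_1,\vc_1)$. It has length at most $J^9$ and last entry $v_4^*\neq0$. By (b) it is not parallel to $\vc_1$. Furthermore $\vz^*\in\scrG_q$, and since $M^{-1}=O(1/X)$,
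\[
\|x_1z_1^*\|+X\max_{j\geq2}|z_j^*|\ll Z^{O(1)}J^{-2}.
\]
Thus replacing $\vz$ by $\vz+j\vz^*$, $1\leq j\leq J$, changes $\widehat V$ by $O(X^6Z^{O(1)}/J)$. We substitute $\vz+j\vz^*$ for $\vz$ in \eqref{error} and average over $j$. Up to a negligible error, the average then falls on the Kloosterman sum alone.

The Kloosterman sum is the product of a sum modulo $q_1$ and a sum modulo $q_2$. The second factor does not depend on $j$, since $q_2\mid\xi(m\vz^*,\vz')$. For the first, the definition of $\xi$ gives
\[
D\vz'\,m\vv\equiv\frac Dq\,\frac{D_0}q\,\xi(m\vz,\vz')\bmod D,\qquad \vv=M\vz .
\]
So the first factor is $q_1^{1/2}\Kl(u+ju^*;q_1)$, where
\[
u\equiv r\,D\vz'\,m\vv,\qquad u^*\equiv r^*D\vz'\vv^*\pmod{q_1},
\]
with units $r,r^*$ depending only on $D,q,f_0,m$ (and $N$). It is therefore enough to prove, for fixed $m$ and $(x_1,\vc_1)$, that
\begin{equation}\label{goal}
\frac1{mX^{11}}\sum_{\vc_2,\vc_3,\vc_4}\sum_q\sum_{\vv\in\scrT}\sum_{\vz'}\Big|\frac1J\sum_{j=1}^J\Kl(u+ju^*;q_1)\Big|\ll X^\epsilon J^{-1/l},
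\end{equation}
where $\vz'\in H'_q$ satisfies \eqref{support}. The sum has $O(mX^{11+\epsilon})$ terms. So we need only consider those for which \eqref{large} holds.

{\bf Step 3: Reduce to generic triples.} By \eqref{chi} and \eqref{support}, the class of $(N,D)\vz'$ has a representative $\vz''$ with
\begin{equation}\label{zbox}
\vz''M\in\ZZ^4,\qquad |z_1''|,|z_2''|,|z_3''|\leq J/X,\qquad 0\leq z_4''<1 .
\end{equation}
Each $\vz''$ arises from at most $Z^4$ classes $\vz'$.

If $m\leq J^2$, put $\vv'=m\vv$ and $i=0$. If $m>J^2$, write $m\vv=m\vv'+i\vv^*$ with $\vv'\in\ZZ^4$ and $0\leq i<m$. In both cases $\vv'$ is an integer vector within $J^3$ of the segment $[\vnull,J^2\vc_1]$. The pair $(u,u^*)$ is the image of
\begin{equation}\label{pair}
(D\vz''\vv',\ D\vz''\vv^*)\bmod q_1
\end{equation}
under a linear bijection that depends only on $D,q,f_0,m,i$. Call $(M,\vv',\vz'')$ \emph{generic} if
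\[
\vv'\notin\RR\vc_1+\RR\vv^*,\qquad \gcd(\vz''\vc_1,c)\leq X^{1/100},\qquad \gcd(D\vz'',q_1)\leq X^{1/100}.
\]

We claim that the other triples contribute $O(J^{O(1)}X^{-1/200})$ to \eqref{goal}. First, by (b) the integer points of $\RR\vc_1+\RR\vv^*$ form a lattice of covolume $\gg X^{1/4}$. The possible $\vv'$ in this plane lie in a symmetric convex set of area $O(J^{O(1)}X)$ containing $\vc_1$ and $\vv^*$. So there are $O(J^{O(1)}X^{3/4})$ of them. Secondly, by (a) and \eqref{zbox} the integer $\vz''\vc_1=O(X)$ determines $\vz''$ up to $J^{O(1)}$ choices. Only $O(X^{99/100+\epsilon})$ of its values violate the second condition. Thirdly, if the last condition fails, then $u$ and $u^*$ have a common factor with $q_1$ larger than $X^{1/100}$. In that case $\Kl(u+ju^*;q_1)\ll X^{\epsilon-1/200}$. This proves the claim.

{\bf Step 4: Count generic triples.} Fix $D$, $q_1$ and the pair \eqref{pair}. We show that there are $O(J^{O(1)}X^{3-1/12})$ generic triples with these data. At the cost of a factor $Z^{O(1)}$, we may fix $\vz''\vv'$ and $\vz''\vv^*$ modulo $1$.

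We have $\vz''\vv^*=z_4''v_4^*+O(J^{10}/X)$ with $1\leq v_4^*\leq J^8$. This confines $\vz''$ to $J^{O(1)}$ balls of radius $J^{O(1)}/X$. Hence there are $J^{O(1)}$ choices for the integer $\vz''\vc_1$ and for the real number $\vz''\vv^*$.

By (a), the vector $\vv'-(v_4'/c)\vc_1$ has length $J^{O(1)}$, and its last entry is zero. Therefore
\[
\vz''\vv'=\frac{v_4'\,(\vz''\vc_1)}c+O\Big(\frac{J^{O(1)}}X\Big).
\]
So $v_4'\,(\vz''\vc_1)$ lies in one of $J^{O(1)}$ classes modulo $c$. By the second condition of genericity, this leaves $J^{O(1)}X^{1/100}$ choices for $v_4'$, for $\vv'$, and for the real number $\vz''\vv'$.

The integer vector $D\vz''$ is now determined up to multiples of the primitive vector orthogonal to $\vc_1,\vv',\vv^*$. By (b) that vector has length greater than $X^{1/8}$. Since $D\vz''$ lies in $J^{O(1)}$ balls of radius $J^{O(1)}X^3$, there are $J^{O(1)}X^{3-1/8}$ choices for it.

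Finally, the columns of $M$ lie in the lattice $\{\vc\in\ZZ^4:\vz''\vc\in\ZZ\}$. It has index at least $q_1X^{-1/100}$ and contains four independent vectors of length $O(X)$. So each of $\vc_2,\vc_3,\vc_4$ has $O(JX^{1/100})$ choices. The asserted bound follows, because $\frac18-\frac4{100}>\frac1{12}$.

{\bf Step 5: Conclusion.} There are $O(X^4)$ values of $D$, then $O(X^\epsilon)$ values of $(q,f_0)$, and at most $m$ values of $i$. For each of these, Lemma \ref{lemLarge} leaves $O(X^4J^4)$ pairs \eqref{pair} for which \eqref{large} holds. By Step 4, the generic triples satisfying \eqref{large} contribute
\[
\ll\frac{J^{O(1)}\,m\,X^{4+4+3-1/12}}{mX^{11}}=J^{O(1)}X^{-1/12}
\]
to \eqref{goal}. For $\eta_1$ small enough this proves \eqref{goal}, and with it Theorem \ref{thmCount}.
\end{proof}

\section{The limit density}\label{secLimit}

We return to the notation of Section \ref{secIntro} and the beginning of Section \ref{secDet}.

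\begin{proof}[Proof of Theorems \ref{thmMain} and \ref{thmDensity}]
The assertions about $\sigma_{\kappa,p}$ are Lemma \ref{lemSigma}. Finitely many types occur for bounded $R$, because $\rho$ is proper and the sets $\scrC_\kappa^\circ$ form a locally finite family.

Put $X=T^{1/n}$ and $s=N/X^d\leq C$. If $B$ is primitive, $\va=\va(B)\in T\scrD$ and $F(\va)=N$, then Lemma \ref{lemDet} gives
\[
\rho(A(B))=\frac s{\Pi(\va/T)}+O(X^{-1}).
\]
Since $\rho\geq\rho_*$, we may assume $s\geq s_0>0$; otherwise the count and the integral in \eqref{main} both vanish. Choose $R_0$ larger than all these values of $\rho$ and than $C/\Pi$ on $\scrD$. Choose a smooth compactly supported $\phi\geq0$ on $G_0$ with $\sum_{\gamma\in\Gamma_0}\phi(\gamma A)=1$ whenever $\rho(A)\leq R_0$. The left side of \eqref{main} equals
\[
\sum_{B\text{ primitive}}\one_\scrD\big(\va(B/X)\big)\,\phi(A(B))\,\one_{F(\va(B))=N}.
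\]
Cover a neighbourhood of $\supp\phi$ by finitely many $\scrC_\kappa$ with $\kappa$ admissible. By Lemma \ref{lemDet}, our sum is at most
\begin{equation}\label{upper}
\sum_\kappa\ \sum_{\substack{B\text{ primitive}\\F_\kappa(B)=N}}\one_\scrD\big(\va(B/X)\big)\,(\phi\one_{\scrC_\kappa})(A(B)),
\end{equation}
and it is at least the same expression with $\scrC_\kappa^\circ$ in place of $\scrC_\kappa$.

Fix $\kappa$. Let $h_1$ be bounded and supported in a fixed compact subset of $\RR_{>0}^d$. Let $h_2\in L^1(G_0)$ be supported where $\tr(\kappa A)>0$, and let $\psi[h_2]$ be the density of the image of $h_2\,d\mu_0$ under $A\mapsto\tr(\kappa A)$. Put
\[
I(h_1,h_2;s)=\int h_1(\valf)\,\psi[h_2]\Big(\frac s{\Pi(\valf)}\Big)\frac{d\valf}{\Pi(\valf)} .
\]
Suppose $h_1,h_2$ are smooth and compactly supported, and take $W(B)=h_1(\va(B))h_2(A(B))$. Then \eqref{siegel} and \eqref{PF} give $\fJ(s)=\zeta(2)\cdots\zeta(n)I(h_1,h_2;s)$. So the sum in Theorem \ref{thmCount} is
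\[
X^{n^2-1}\bigg(\frac{\fS_\kappa(N)}{\zeta(d)}\,I(h_1,h_2;s)+O(X^{-\vartheta})\bigg).
\]

The image under $\Pi$ of Lebesgue measure on a compact subset of $\RR^d_{>0}$ has bounded density. Hence $I(h_1,h_2;s)\ll\|h_1\|_\infty\|h_2\|_1$ uniformly for $s\geq s_0$. Splitting $\psi[h_2]$ into a bounded part and a part of small $L^1$ norm shows also that, for fixed $h_2$, $I(h_1,h_2;s)\to0$ uniformly in $s\geq s_0$ when $h_1$ stays bounded and tends to zero in $L^1$.

The sets $\partial\scrD$ and $\scrC_\kappa\setminus\scrC_\kappa^\circ$ are null, and $\tr(\kappa A)\geq\rho_*$ on $\scrC_\kappa$. We can therefore approximate $\one_\scrD$ and $\phi\one_{\scrC_\kappa}$ from above, and $\one_\scrD$ and $\phi\one_{\scrC_\kappa^\circ}$ from below, by non-negative smooth functions $h_1,h_2$ as above, with arbitrarily small $L^1$ error. As $\fS_\kappa$ is bounded, \eqref{upper} and the corresponding lower bound are both equal to
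\[
\frac{X^{n^2-1}}{\zeta(d)}\bigg(\sum_\kappa\fS_\kappa(N)\,I(\one_\scrD,\phi\one_{\scrC_\kappa};s)+o(1)\bigg),
\]
uniformly in $N$. By unfolding, the sum of $\psi[\phi\one_{\scrC_\kappa}]$ over the matrices $\kappa$ of one type equals $\psi_\kappa$ almost everywhere on $(0,R_0]$. Finally $X^{n^2-1}=T^{d-d/n}$, and the substitution $\valf\mapsto\valf/T$ gives \eqref{main} with the density \eqref{density}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Take $T=N^{n/d}$ and $\scrD=[\lambda_1,\lambda_2]^d$, so that $T^{d-d/n}=N^{d-2}$. The image of Lebesgue measure on $\scrD$ under $1/\Pi$ has positive density on the interval $(\lambda_2^{-d/n},\lambda_1^{-d/n})$. By hypothesis this interval meets $(\rho_*,\infty)$. The function $\rho$ is continuous and unbounded on the connected space $\GamGG$, so it takes values in the interval on a non-empty open set. Hence some $\psi_\kappa$ has positive integral over the interval. Since $\fS_\kappa(N)\asymp1$, the main term in \eqref{main} is $\asymp N^{d-2}$.
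\end{proof}

\end{document}
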